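\documentclass[11pt,a4paper,leqno]{amsart}
\usepackage{amsmath,amsthm,amssymb,esint}
\usepackage[colorlinks,citecolor=blue,linkcolor=magenta]{hyperref}
\calclayout
\allowdisplaybreaks

\theoremstyle{plain}
\newtheorem{theorem}[equation]{Theorem}
\newtheorem{lemma}[equation]{Lemma}
\newtheorem{corollary}[equation]{Corollary}
\newtheorem{proposition}[equation]{Proposition}
\theoremstyle{remark}
\newtheorem{remark}[equation]{Remark}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\tL}{\widetilde{L}}
\newcommand{\tom}{\widetilde{\omega}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\Lip}{Lip}
\DeclareMathOperator{\dist}{dist}

\begin{document}

\title[The regularity problem in non-divergence form]{The regularity problem for non-divergence form elliptic operators}
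\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We solve the $L^p$ regularity problem for real uniformly elliptic operators $L=\sum A_{ij}(x)\,\partial_i\partial_j$ in $\R^{n+1}$ whose coefficients do not depend on the transversal variable. No estimate depends on the smoothness of the coefficients. In the half-space, and above graphs which are convex or have small Lipschitz constant, the problem is solvable in $L^p(\R^n)$ for $n-\eps<p<\infty$, and $n$ cannot be lowered. Above an arbitrary Lipschitz graph it is solvable for $p$ near $1$ in $L^p(w)$, where $w$ is the invariant density of $L$. For $n\ge3$ it may then fail in $L^p(\R^n)$ for all $p$ at once. We treat $L$ as a degenerate operator with weight $w$ and follow the scheme that L.~Chen, J.M.~Martell and C.~Prisuelos-Arribas used for conical square functions: estimates are proved in $L^p(v\,dw)$ for a whole class of weights $v$, and Lebesgue measure is recovered with $v=w^{-1}$. We need neither $w\in A_2$ nor a weighted Poincar\'e inequality.
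\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

The regularity problem asks whether Dirichlet data with one derivative in $L^p$ give solutions whose gradient is non-tangentially controlled in $L^p$. For the Laplacian in Lipschitz domains it was solved in \cite{JK,Ve}. For divergence form operators with real coefficients independent of the transversal variable, the symmetric case is in \cite{KP}. The non-symmetric case was settled, for $p$ close to $1$, by S.~Hofmann, C.~Kenig, S.~Mayboroda and J.~Pipher \cite{HKMP}, using the solution of the Kato problem. More recent work covers coefficients satisfying Carleson conditions and rough domains \cite{DHP,MPT,MT}.

Much less is known in non-divergence form. The potential theory was developed in \cite{Ba,FS,FGMS,EK}, and the Dirichlet problem was studied in \cite{Ri,DPP,DW} under Carleson conditions on the oscillation of the coefficients or on their distance to a good operator. The work closest to ours is that of L.~Escauriaza, P.~Hidalgo-Palencia and S.~Hofmann \cite{EHH}. They prove the Kato square root estimate in $L^2(w)$, where $w$ is the positive global solution of the adjoint equation, under the assumption $w\in A_2$. In terms of boundary value problems this concerns block matrices in the half-space. The assumption holds for coefficients with small BMO norm, but it does not follow from ellipticity. We know of no earlier regularity estimate for transversally independent coefficients with constants depending only on ellipticity.

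This paper gives the non-divergence counterpart of \cite{HKMP}, with no assumption on $w$ or on the structure of the matrix. The answer differs from the one in divergence form: for Lebesgue measure the good exponents are the large ones.

Let us fix the setting. We take $n\ge2$ and write points of $\R^{n+1}$ as $X=(x,t)$. Let $A=A(x)$ be a real symmetric $(n+1)\times(n+1)$ matrix such that, for some $0<\lambda\le 1$,
\begin{equation}\label{ellip}
\lambda|\xi|^2\le A(x)\xi\cdot\xi\le\lambda^{-1}|\xi|^2,\qquad x\in\R^n,\ \xi\in\R^{n+1}.
\end{equation}
Let $\psi:\R^n\to\R$ satisfy $\Lip\psi\le M$, and set
\[
L=\sum_{i,j=1}^{n+1}A_{ij}(x)\,\partial_i\partial_j,\qquad \Omega=\{(x,t):t>\psi(x)\}.
\]
As is customary for these operators, we assume that $A$ is smooth and prove estimates that do not depend on this; see Remark \ref{rem:meas} for measurable coefficients. For $f$ bounded and continuous, $u_f$ is the bounded solution of $Lu=0$ in $\Omega$ with $u_f(x,\psi(x))=f(x)$.

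Lebesgue averages of $|\nabla u|$ are not suitable here, since ellipticity does not even give an interior $W^{1,1}$ estimate \cite{LST}. We use difference quotients instead:
\[
\cN u(x):=\sup_{(y,t)\in\Gamma(x)}\frac{|u(y,t)-u(x,\psi(x))|}{t-\psi(y)},\qquad
\Gamma(x):=\{(y,t):|y-x|<t-\psi(y)\}.
\]
This function dominates the averaged non-tangential maximal function of $\nabla u$ when the averages are taken against $w$, see \eqref{cacc}. Here $w$ is the \emph{invariant density}, that is, the positive solution of $\sum_{i,j\le n}\partial_i\partial_j(A_{ij}w)=0$ in $\R^n$. Recall also that $g\ge0$ is a \emph{Haj\l asz gradient} of $f$ if
\begin{equation}\label{haj}
|f(x)-f(y)|\le|x-y|\,\big(g(x)+g(y)\big)
\end{equation}
for all $x,y$ outside a null set. The following theorem is a sample of our results; the general statements are in Section \ref{sec:main}.

\begin{theorem}\label{thm:intro}
Let $L$ and $\Omega$ be as above.
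\begin{enumerate}
\item[$(a)$] There is $\eps=\eps(n,\lambda)>0$ with the following property. Let $n-\eps<p<\infty$, and assume that $\psi$ is convex \textup{(}for instance $\Omega=\R^{n+1}_+$\textup{)} or that $M\le M_0(n,\lambda,p)$. Then, for every compactly supported Lipschitz function $f$,
\[
\|\cN u_f\|_{L^p(\R^n)}\le C(n,\lambda,M,p)\,\|\nabla f\|_{L^p(\R^n)}.
\]
\item[$(b)$] For every $p<n$ there is an operator $L$ for which this estimate fails in $\R^{n+1}_+$.
\item[$(c)$] For every $M$ there is $q_0=q_0(n,\lambda,M)>1$ such that, if $1\le p<q_0$, $f$ is bounded and Lipschitz, and $g$ is a Haj\l asz gradient of $f$, then
\[
\|\cN u_f\|_{L^p(w)}\le C(n,\lambda,M,p)\,\|g\|_{L^p(w)}.
\]
\item[$(d)$] If $n\ge3$, there are $L$, $\Omega$ and $f\in C_c^\infty(\R^n)$ such that $\cN u_f$ belongs to no $L^p(\R^n)$, $0<p\le\infty$.
\end{enumerate}
\end{theorem}

The strategy comes from the work of Chen, Martell and Prisuelos-Arribas \cite{CMP} on conical square functions for the degenerate operators $-w^{-1}\operatorname{div}(wA\nabla)$, $w\in A_2$; see also \cite{CMR}. They work on $(\R^n,dw)$, control conical square functions by Carleson functionals in a way that survives an $A_\infty$ change of measure, prove bounds in $L^p(v\,dw)$ for a class of weights $v$, and finally take $v=w^{-1}$. The last step costs a reverse H\"older condition on $w$, which for them is a hypothesis. In our problem the operator produces its own weight, and the Alexandrov--Bakelman--Pucci estimate gives $w\in RH_{n'}$ for free \cite{FS}. This is the origin of the exponent $n$ in Theorem \ref{thm:intro}.

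The difficulty is that $w$ is only an $A_\infty$ weight, so the weighted Sobolev theory behind \cite{CMP} is not available. Two estimates replace it. The first exploits the weak oscillation of the matrix $wA$ to cancel the error made by mollifying the boundary data (Proposition \ref{prop:bil}). The second is a conical square function estimate for positive supersolutions of the adjoint equation (Proposition \ref{prop:square}). Several other ideas are borrowed. The argument that turns square function bounds into an $A_\infty$ property is that of \cite{KKPT}. Square functions adapted to a power of the solution appear in \cite{DPP}. The duality between the regularity problem and an adjoint Poisson problem is used in \cite{MPT}, and Haj\l asz spaces were brought to the regularity problem in \cite{MT}.

Section \ref{section:prelim} collects notation and known facts, and Section \ref{sec:main} states the weighted theorems. The two estimates just mentioned are proved in Section \ref{sec:aux}, and the weighted theorems in Section \ref{sec:proofs}. In Section \ref{sec:unw} we pass to Lebesgue measure, construct the examples and deduce Theorem \ref{thm:intro}. The appendix contains a decomposition of the boundary data.

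\section{Preliminaries}\label{section:prelim}

Implicit constants may depend on $n$, $\lambda$, $M$, and on the exponents and constants in the hypotheses of each statement. The letters $P,Q,R,S$ denote dyadic cubes of $\R^n$. A cube $Q$ has side $\ell(Q)$ and center $x_Q$, and $CQ$ is its concentric dilate. We put
\[
\delta(X)=\dist(X,\partial\Omega),\qquad X_Q=\big(x_Q,\psi(x_Q)+\ell(Q)\big).
\]

\subsection{Weights}

By \cite{FS,Es} (see also \cite{EHH}), the equation $\sum_{i,j\le n}\partial_i\partial_j(A_{ij}w)=0$ has a smooth positive solution in $\R^n$, and
\begin{equation}\label{wRH}
w\in RH_{n'},\qquad n'=\tfrac n{n-1},
\end{equation}
with constant depending only on $n$ and $\lambda$. In particular $w\in A_\infty$ and $w$ is doubling. We write $dw=w\,dx$ in $\R^n$ and $dW=w(x)\,dx\,dt$ in $\R^{n+1}$.

As in \cite{CMP}, $A_p(w)$ and $RH_p(w)$ are the Muckenhoupt and reverse H\"older classes for the measure $dw$, $\cM^w$ is the uncentered maximal operator for $dw$, and $\cM^w_q\theta=(\cM^w|\theta|^q)^{1/q}$. The definitions give
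\begin{equation}\label{dual}
w^{-1}\in A_p(w)\iff w\in RH_{p'},\qquad w^{-1}\in RH_{r'}(w)\iff w\in A_r.
\end{equation}
For $1<p<q<\infty$ one has, by \cite[Lemma 4.4]{AM},
\begin{equation}\label{AM}
v\in A_p(w)\cap RH_{(q/p)'}(w)\iff v^{1-p'}\in A_{p'/q'}(w).
\end{equation}
We also use the Coifman--Rochberg inequality: if $0<a<q'<\infty$ and $C$ is fixed, then
\begin{equation}\label{CR}
\fint_{CR}(\cM^w_{q'}\theta)^a\,dw\lesssim\inf_R\,(\cM^w_{q'}\theta)^a.
\end{equation}
Finally, $\|f\|_{\dot M^{1,p}(vdw)}$ is the infimum of $\|g\|_{L^p(vdw)}$ over all Haj\l asz gradients $g$ of $f$. For Lebesgue measure and $1<p<\infty$ it is comparable to $\|\nabla f\|_{L^p(\R^n)}$, see \cite{Ha}.

\subsection{Non-divergence form operators}

Since $A$ and $w$ do not depend on $t$, the formal adjoint of $L$ with respect to $dW$,
\[
\tL h:=w^{-1}\sum_{i,j=1}^{n+1}\partial_i\partial_j(A_{ij}\,w\,h),
\]
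satisfies $\tL1=0$. Thus $\tL$ has principal part $A$ and no term of order zero. Expanding the identity $\int L(\zeta^2(u-c)^2)\,dW=0$ for a cut-off function $\zeta$ gives Caccioppoli's inequality for solutions of $Lu=0$, with respect to $dW$. Hence, for a small $c=c(M)$ and $B_{x,\sigma}=B((x,\psi(x)+\sigma),c\sigma)$,
\begin{equation}\label{cacc}
\sup_{\sigma>0}\Big(\fint_{B_{x,\sigma}}|\nabla u|^2\,dW\Big)^{1/2}\lesssim\cN u(x).
\end{equation}

The next lemma contains the potential theory that we take from the literature.

\begin{lemma}[\cite{Ba,FGMS}, \cite{GT}]\label{lem:basic}
There are $\alpha\in(0,1)$ and $C_0\ge2$, depending only on $n,\lambda,M$, such that the following holds for $X_0\in\partial\Omega$ and $\rho>0$.
\begin{enumerate}
\item[$(a)$] If $u\ge0$ solves $Lu=0$ or $\tL u=0$ in a ball $2B$, then $\sup_Bu\lesssim\inf_Bu$.
\item[$(b)$] If $u$ solves $Lu=0$ or $\tL u=0$ in $D=\Omega\cap B(X_0,\rho)$ and vanishes continuously on $\partial\Omega\cap B(X_0,\rho)$, then $|u(X)|\lesssim(|X-X_0|/\rho)^\alpha\sup_D|u|$ in $D$.
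\item[$(c)$] Let $u_1,u_2$ be positive solutions of $Lu=0$ in $\Omega\cap B(X_0,C_0\rho)$ that vanish continuously on $\partial\Omega\cap B(X_0,C_0\rho)$, and let $X_1=X_0+(0,\rho)$. Then $u_1\lesssim u_1(X_1)$ and $u_1/u_2\approx u_1(X_1)/u_2(X_1)$ in $\Omega\cap B(X_0,\rho)$.
\end{enumerate}
\end{lemma}

In \cite{Ba,FGMS} solutions of $\tL h=0$ are called normalized adjoint solutions, and the normalization uses a Green function with distant pole. By $(a)$, any other positive adjoint solution, such as $w$, may be used instead. We refer to $(c)$ as the comparison principle.

By $(b)$, a bounded solution in $\Omega$ which vanishes on $\partial\Omega$ is zero. Exhausting $\Omega$ by bounded Lipschitz domains, we obtain $u_f$ and the elliptic measures $\omega^X$ of $L$ and $\tom^Y$ of $\tL$. We regard them as probability measures on $\R^n$. The Green function $G$ is defined by the same exhaustion and normalized so that
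\[
-L\int_\Omega G(\cdot,Y)\phi(Y)\,dW(Y)=\phi,\qquad -\tL\int_\Omega G(X,\cdot)\phi(X)\,dW(X)=\phi.
\]
Letting the pole tend to infinity and using Lemma \ref{lem:basic}, we also get a solution $U>0$ of $LU=0$ in $\Omega$ that vanishes continuously on $\partial\Omega$. Set
\[
k_Q:=\frac{U(X_Q)}{\ell(Q)},\qquad k_R^*(x):=\sup\{k_Q:\ x\in Q\subset R\}.
\]
By the comparison principle, another choice of $U$ changes the ratios $k_Q/k_R$ only by a bounded factor.

\subsection{Whitney regions and oscillations}

Fix a radial $\varphi\in C_c^\infty(B(0,1))$ with $\varphi\ge0$ and $\int\varphi=1$. For a kernel $\phi$ write $\phi_s=s^{-n}\phi(\cdot/s)$, and for data $f$ write $f_s=\varphi_s*f$. We use the Dahlberg--Kenig--Stein parametrization
\[
[x,s]:=(x,\Psi(x,s)),\qquad\Psi(x,s):=(2M+1)s+\psi_s(x).
\]
Since $M+1\le\partial_s\Psi\le3M+1$, it maps $\R^{n+1}_+$ onto $\Omega$ in a smooth and bi-Lipschitz way. Moreover $s\approx\delta([x,s])$ and $dW=\partial_s\Psi\,w(x)\,dx\,ds$. We treat $(x,s)$ as coordinates on $\Omega$. From now on $\nabla=\nabla_{x,s}$ for functions on $\Omega$, while $\nabla_X$ is the Euclidean gradient.

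For a cube $Q$ of side $\ell$ define, in these coordinates,
\[
I_Q=Q\times(\ell/2,\ell],\qquad I_Q^*=3Q\times(\ell/4,2\ell),\qquad I_Q^{**}=5Q\times(\ell/8,4\ell).
\]
Each of these sets has $W$-measure comparable to $\ell\,w(Q)$. For a continuous function $h$ on $\Omega$ put
\[
h_Q=\fint_{I_Q^*}h\,dW,\quad o_Q(h)=\fint_{I_Q^*}|h-h_Q|\,dW,\quad m_Q(h)=\sup_{I_Q^{**}}|h|,\quad h^*(x)=\sup_{Q\ni x}m_Q(h).
\]
We write $Q\sim Q'$ if the closures of $I_Q$ and $I_{Q'}$ meet. In that case, by doubling,
\begin{equation}\label{neigh}
|h_Q-h_{Q'}|\lesssim o_Q(h)+o_{Q'}(h).
\end{equation}

\section{Main results}\label{sec:main}

The range of solvability is governed by one condition on $U$. For $1<q<\infty$ we say that $(\mathrm{RH}_q)$ holds if, for all dyadic $R$,
\begin{equation}\label{RH}
\Big(\fint_R(k_R^*)^q\,dw\Big)^{1/q}\le C\,k_R.
\end{equation}
Let $p_+$ be the supremum of these exponents $q$. Our first result shows that $p_+>1$ always, and identifies two cases in which $p_+$ is large.

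\begin{theorem}\label{thm:RH}
Let $L$ and $\Omega$ be as in the introduction.
\begin{enumerate}
\item[$(a)$] $(\mathrm{RH}_{q_0})$ holds for some $q_0=q_0(n,\lambda,M)>1$.
\item[$(b)$] If $\psi$ is convex, then $(\mathrm{RH}_q)$ holds for every $q<\infty$.
\item[$(c)$] Given $q<\infty$, there is $M_0=M_0(n,\lambda,q)>0$ such that $(\mathrm{RH}_q)$ holds if $M\le M_0$.
\end{enumerate}
In all cases the constant in \eqref{RH} depends only on $n,\lambda,M$ and the exponent.
\end{theorem}

The second result solves the regularity problem in weighted spaces.

\begin{theorem}\label{thm:main}
Assume $(\mathrm{RH}_q)$. Let $1\le p<q$ and $v\in A_p(w)\cap RH_{(q/p)'}(w)$. Then, for every bounded Lipschitz function $f$,
\begin{equation}\label{mainest}
\|\cN u_f\|_{L^p(vdw)}\approx\|f\|_{\dot M^{1,p}(vdw)}.
\end{equation}
Conversely, if \eqref{mainest} holds with $v\equiv1$ for some $p>1$, then $(\mathrm{RH}_p)$ holds.
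\end{theorem}

In particular, the regularity problem in $L^p(w)$ is solvable for $1\le p<p_+$ and is not solvable for $p>p_+$.

\section{Auxiliary results}\label{sec:aux}

\subsection{Estimates for the Green function}

The following bounds are standard consequences of Lemma \ref{lem:basic}. We give the argument because $\Omega$ is unbounded.

\begin{lemma}\label{lem:green}
Let $X,Y\in\Omega$, and let $S$ be a cube with $|X-X_S|\lesssim\ell(S)$.
\begin{enumerate}
\item[$(a)$] $\int_{\{\sigma\le s\le2\sigma\}}G(X,\cdot)\,dW\lesssim\sigma^2$ for every $\sigma>0$.
\item[$(b)$] If $\delta(X)\approx\delta(Y)\approx|X-Y|\approx\ell(S)$, then $G(X,Y)\approx\ell(S)/w(S)$.
\item[$(c)$] If $|X-Y|\ge\delta(X)/2$ and $|X-Y|\approx\ell(S)$, then
\[
G(X,Y)\lesssim\frac{U(X)}{U(X_S)}\Big(\frac{\delta(Y)}{\ell(S)}\Big)^\alpha\frac{\ell(S)}{w(S)}.
\]
\end{enumerate}
\end{lemma}

\begin{proof}
$(a)$ Let $z$ be the corresponding potential in a bounded domain of the exhaustion. Its maximum $m$ is attained in the layer $\{\sigma\le s\le2\sigma\}$. Consider the ball of radius $K\sigma$ centered at the boundary point below the maximum point. There we compare $z$ with a paraboloid plus $m$ times the elliptic measure of the spherical part of the boundary. Lemma \ref{lem:basic}$(b)$ gives $m\le CK^2\sigma^2+CK^{-\alpha}m$, and we take $K$ large.

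$(b)$ Let $B$ be a ball centered at $Y$, of radius comparable to $\ell(S)$, with $4B\subset\Omega\setminus\{X\}$. Put $z=\int_BG(\cdot,Y')\,dW(Y')$. Harnack's inequality for $\tL$ gives $z(X)\approx G(X,Y)W(B)$, and $z\lesssim\ell(S)^2$ by $(a)$. Comparison with a paraboloid gives $z\gtrsim\ell(S)^2$ on $\frac12B$. A radial barrier extends this to $3B$, and Harnack's inequality for $L$ extends it to $X$.

$(c)$ If $\delta(X)$ is much smaller than $\ell(S)$, apply the comparison principle to $G(\cdot,Y)$ and $U$. This replaces $X$ by a point $X'$ with $\delta(X')\approx|X'-Y|\approx\ell(S)$. So we may assume $\delta(X)\approx\ell(S)$, and then $U(X)\approx U(X_S)$. By $(b)$ and the maximum principle for $\tL$, we have $G(X,\cdot)\lesssim\ell(S)/w(S)$ outside $B(X,c\delta(X))$, for any fixed small $c$. Lemma \ref{lem:basic}$(b)$ for $\tL$ supplies the remaining factor.
\end{proof}

\subsection{Carleson conditions and change of measure}

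Given a weight $\sigma$, we call a sequence $\kappa_Q\ge0$ \emph{$\sigma$-Carleson} if $\sum_{Q\subset R}\kappa_Q^2\,\sigma(Q)\lesssim\sigma(R)$ for all $R$. Such a sequence is bounded, and the dyadic Carleson embedding theorem gives
\begin{equation}\label{embed}
\sum_Q\kappa_Q^2\,c_Q\,\sigma(Q)\lesssim\int\sup_{Q\ni x}c_Q\,d\sigma(x),\qquad c_Q\ge0.
\end{equation}
For a locally integrable function $b$ define
\[
a_Q(b,\sigma)=\frac1{\sigma(Q)}\sup\Big\{\Big|\int b\,\phi\,dx\Big|:\ \operatorname{supp}\phi\subset9Q,\ \int\phi\,dx=0,\ \Lip\phi\le\frac1{\ell(Q)}\Big\}.
\]
Part $(a)$ of the next lemma is a discrete, local form of the principle in \cite[Section 4.3]{CMP} that the Carleson functional controls the conical one for every $A_\infty$ weight. Part $(b)$ is a variant of the summation conditions in \cite{FKP,Bu}.

\begin{lemma}\label{lem:carl}
$(a)$ Every $1$-Carleson sequence is $w$-Carleson.

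$(b)$ If $\sigma\in A_\infty$ and $|b|\le\sigma$, then $a_Q(b,\sigma)$ is $\sigma$-Carleson.
\end{lemma}

\begin{proof}
$(a)$ Normalize the Carleson constant to be $1$, and consider the conical function $\mathcal A_R=\sum_{Q\subset R}\kappa_Q^2\one_Q$. The maximal cubes $Q$ with $\sum_{Q\subset Q'\subset R}\kappa_{Q'}^2>2$ cover at most half of $R$, and for them this sum is at most $3$. Iterating, $|\{\mathcal A_R>3j\}|\le2^{-j}|R|$. Hence $\fint_R\mathcal A_R^n\,dx\lesssim1$. H\"older's inequality and \eqref{wRH} give $\int\mathcal A_R\,dw\lesssim w(R)$.

$(b)$ There are $3^n$ dyadic grids such that every $9Q$ lies in a cube $P$ of one of them with $\ell(P)\approx\ell(Q)$. Fix one grid, let $\Delta_P$ be its martingale differences, and put $d_P=\|\Delta_Pb\|_\infty|P|/\sigma(P)$. We claim that
\begin{equation}\label{buckley}
\sum_{P\subset P_0}d_P^2\,\sigma(P)\lesssim\sigma(P_0).
\end{equation}
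Let $\varsigma$ be either $\sigma$ or $2\sigma+b$, so that $\varsigma\approx\sigma$. Write $\langle\cdot\rangle$ for Lebesgue averages and $\Lambda(y)=y\log y$. The average of $\varsigma$ over a child of $P$ is at most $2^n\langle\varsigma\rangle_P$, so Taylor's formula gives
\[
\frac{\|\Delta_P\varsigma\|_\infty^2\,|P|}{\langle\varsigma\rangle_P}\lesssim\sum_{P'\text{ child of }P}\Lambda(\langle\varsigma\rangle_{P'})|P'|-\Lambda(\langle\varsigma\rangle_P)|P|.
\]
The sum over $P\subset P_0$ telescopes. It is at most $\int_{P_0}\varsigma\log(\varsigma/\langle\varsigma\rangle_{P_0})\,dx$, which is $\lesssim\sigma(P_0)$ by the reverse H\"older inequality. This proves \eqref{buckley}.

If $\phi$ is admissible for $a_Q$ and $9Q\subset P$ as above, then $\phi=\sum_{P'\subset P}\Delta_{P'}\phi$ uniformly, and $\|\Delta_{P'}\phi\|_1\lesssim|P'|\,\ell(P')/\ell(P)$. By the Cauchy--Schwarz inequality,
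\[
a_Q(b,\sigma)^2\sigma(Q)\lesssim\frac1{\sigma(P)}\Big(\sum_{P'\subset P}\frac{\ell(P')}{\ell(P)}\,d_{P'}\,\sigma(P')\Big)^2\lesssim\sum_{P'\subset P}\frac{\ell(P')}{\ell(P)}\,d_{P'}^2\,\sigma(P').
\]
Each $P$ arises from boundedly many $Q$. Sum over $Q\subset R$ and apply \eqref{buckley} to boundedly many cubes $P_0$ near $R$, of size comparable to $\ell(R)$.
\end{proof}

\subsection{A bilinear estimate}

If $f$ is Lipschitz, then $Lf_s$ has size $\kappa_Q/\ell(Q)$ on $I_Q$, for some Carleson sequence $\kappa$. This is only square summable over the scales. The next result gains a second small factor.

\begin{proposition}\label{prop:bil}
Let $F$ be either the coordinate $s$, or the function $F[x,s]=f_s(x)$ with $\Lip f\le1$. Then $|LF|\lesssim1/s$, and there is a $w$-Carleson sequence $\kappa$, with constant $\lesssim1$, such that for every $h\in C_c(\Omega)$
\begin{equation}\label{bil}
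\Big|\int_\Omega h\,LF\,dW\Big|\lesssim\sum_Q\big(\kappa_Q\,o_Q(h)+\kappa_Q^2\,m_Q(h)\big)\,w(Q).
\end{equation}
\end{proposition}

\begin{proof}
\emph{Step 1: reduction.} Let $\kappa^0_Q$ be the sum of all the numbers $a_Q(\partial_jf,1)$, $a_Q(\partial_j\psi,1)$ and $a_Q(A_{ij}w,w)$; when $F=s$ take $f=0$. Put $\kappa_Q=\sum_{Q'\sim Q}\kappa^0_{Q'}$. Both sequences are $w$-Carleson, by Lemma \ref{lem:carl} and doubling.

Let $y=(x,s)$ and $\hat A_{ab}=A\nabla_Xy_a\cdot\nabla_Xy_b$. Since $Lx_i=0$, the chain rule gives $LF=\hat A:\nabla^2F+(Ls)\,\partial_sF$. Applying this to $t=\Psi$, for which $Lt=0$, we find $Ls=-(\partial_s\Psi)^{-1}\hat A:\nabla^2\psi_s$. Therefore
\begin{equation}\label{LF}
LF\,dW=\big(\partial_s\Psi\,\hat A:\nabla^2F-\partial_sF\,\hat A:\nabla^2\psi_s\big)\,w\,dx\,ds,
\end{equation}
and in particular $|LF|\lesssim1/s$.

Let $e$ denote $f$ or $\psi$. We use the identity $\partial_s\phi_s=-\operatorname{div}_x\big((z\phi)_s\big)$, valid for any kernel $\phi=\phi(z)$. It shows that each first derivative of $e_s$ has the form $\phi_s*\nabla e$, with $\phi\in C_c^\infty(B(0,1))$ vector valued. It also shows that each second derivative $\partial^2e_s$ is a finite sum of terms
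\begin{equation}\label{tang}
\partial_{x_i}g,\qquad g=\phi_s*\nabla e,\quad 1\le i\le n.
\end{equation}
Any derivative of $\phi_s$, in $x$ or in $s$, has integral zero. Hence on $I_Q^*$, with $b=A_{ij}w$ and $b_s=\varphi_s*b$,
\begin{equation}\label{sizes}
s|\nabla g|+s|\nabla^2e_s|+s^2|\nabla^3e_s|\lesssim\kappa^0_Q,\qquad
|b_s|\lesssim\frac{w(Q)}{|Q|},\qquad s|\nabla b_s|\lesssim\kappa_Q^0\,\frac{w(Q)}{|Q|}.
\end{equation}
Since $\nabla_Xs=(\partial_s\Psi)^{-1}(-\nabla_x\Psi,1)$, formula \eqref{LF} expresses $\int h\,LF\,dW$ as a finite sum of integrals
\[
\iint h\,c\,b\,\partial^2e_s\,dx\,ds,\qquad b=A_{ij}w,
\]
where $c$ is a smooth function of $\nabla\Psi$ and $\partial_sF$. Thus $|c|\lesssim1$, and $s|\nabla c|\lesssim\kappa_Q^0$ on $I_Q^*$. Note that $b$ depends only on $x$.

\emph{Step 2: smoothing.} Take a smooth Whitney partition of unity $\{\pi_Q\}$, with $\pi_Q$ supported in a slight dilate of $I_Q$. Put $\bar h=\sum h_Q\pi_Q$ and $H=\bar h\,c\,b_s$. Then
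\[
h\,c\,b=\sum_Q\pi_Q(h-h_Q)\,c\,b+\sum_Q\pi_Qh_Q\,c\,(b-b_s)+H.
\]
By \eqref{sizes} and $|b|\lesssim w$, the first sum contributes at most $C\sum\kappa_Q^0\,o_Q(h)\,w(Q)$.

For the second sum fix $Q$ and $s$. The function $\Phi=\pi_Qh_Q\,c\,\partial^2e_s$ of $x$ is supported in $3Q$, and $\Lip\Phi\lesssim m_Q(h)\kappa_Q^0\,\ell(Q)^{-2}$. The function $\Phi-\varphi_s*\Phi$ has integral zero and is supported in $9Q$. So
\[
\Big|\int\Phi\,(b-b_s)\,dx\Big|=\Big|\int(\Phi-\varphi_s*\Phi)\,b\,dx\Big|\lesssim\frac{m_Q(h)\,(\kappa_Q^0)^2\,w(Q)}{\ell(Q)}.
\]
We integrate over $s\approx\ell(Q)$ and sum over $Q$. The result is bounded by the right-hand side of \eqref{bil}.

\emph{Step 3: the smooth part.} The function $H$ is smooth and compactly supported. For $g$ as in \eqref{tang}, we integrate by parts in $s$ and then in $x_i$:
\[
\iint H\,\partial_{x_i}g\,dx\,ds=\iint s\,\big(\partial_{x_i}H\,\partial_sg-\partial_sH\,\partial_{x_i}g\big)\,dx\,ds.
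\]
By \eqref{neigh} and \eqref{sizes}, on $I_Q$ we have
\[
s|\nabla H|\lesssim\frac{w(Q)}{|Q|}\sum_{Q'\sim Q}\big(o_{Q'}(h)+\kappa_Q^0\,m_{Q'}(h)\big),\qquad s|\nabla g|\lesssim\kappa_Q^0.
\]
Since $\iint_{I_Q}dx\,ds/s\approx|Q|$, summing over $Q$ gives \eqref{bil}.
\end{proof}

\subsection{A conical square function estimate for the adjoint operator}

In this subsection $0<\gamma<1$, and $h$ is smooth, positive and bounded in $\Omega$, with $\tL h\le0$. By the chain rule,
\[
d\nu:=-\tL(h^\gamma)\,dW
\]
is a non-negative measure. The next lemma takes the place of the weighted Poincar\'e inequality.

\begin{lemma}\label{lem:osc}
For every $Q$,
\[
\big(m_Q(h)^{\gamma-2}\,o_Q(h)^2+m_Q(h)^{-\gamma}\,o_Q(h^\gamma)^2\big)\,w(Q)\lesssim\ell(Q)\,\nu(I_Q^{**}).
\]
\end{lemma}

\begin{proof}
Let $B$ be a Euclidean ball with center $Y_0$ and radius comparable to $\ell(Q)$, such that $\overline{2B}\subset I_Q^{**}$. Let $G'$ be the Green function of $2B$, and $\varpi^Y$ the elliptic measure of $\tL$ in $2B$. Then
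\[
h(Y)^\gamma-\int h^\gamma\,d\varpi^Y=\int_{2B}G'(X,Y)\,d\nu(X).
\]
Comparison with a paraboloid, for the operator $L$, gives $\int_BG'(X,Y)\,dW(Y)\lesssim\ell(Q)^2$. Hence
\begin{equation}\label{riesz}
\int_B\Big(h(Y)^\gamma-\int h^\gamma\,d\varpi^Y\Big)dW(Y)\lesssim\ell(Q)^2\,\nu(2B).
\end{equation}
For $a,b>0$ put $D(a,b)=|a-b|^2\max\{a,b\}^{\gamma-2}$. Taylor's formula gives
\[
a^\gamma-b^\gamma\ge\gamma a^{\gamma-1}(a-b)+\tfrac12\gamma(1-\gamma)D(a,b).
\]
We take $a=h(Y)$, $b=h(Z)$ and integrate against $d\varpi^Y(Z)$. The linear term has non-negative integral because $\tL h\le0$. Also $\varpi^Y\approx\varpi^{Y_0}$ for $Y\in B$, by Harnack's inequality. So \eqref{riesz} yields
\[
\fint_B\int D(h(Y),h(Z))\,d\varpi^{Y_0}(Z)\,dW(Y)\lesssim\frac{\ell(Q)}{w(Q)}\,\nu(2B).
\]
If $a,b\le m$, then $|a-b|^2\le m^{2-\gamma}D(a,b)$ and $|a^\gamma-b^\gamma|^2\le m^\gamma D(a,b)$. By Jensen's inequality we obtain the desired bounds for the mean oscillations of $h$ and $h^\gamma$ on $B$. To finish, cover $I_Q^*$ by a connected family of boundedly many such balls, with substantial overlaps.
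\end{proof}

We now fix the cut-off functions used here and in Section \ref{sec:atoms}. Let $\eta$ be smooth and non-increasing, with $\eta=1$ on $(-\infty,1]$ and $\eta=0$ on $[2,\infty)$. Given $R$ and $0<\eps<\ell(R)$, let $\zeta_R$ be a standard cut-off equal to $1$ on $20R$ and supported in $21R$. Set
\[
\eta_R(s)=\eta\Big(\frac s{4\ell(R)}\Big),\qquad\chi[x,s]=\zeta_R(x)\,\eta_R(s)\,\big(1-\eta(s/\eps)\big).
\]
Let $\cD_R$ be the family of cubes $Q$ such that $I_Q^{**}$ meets the support of $\chi$. They all lie in a fixed dilate $CR$. Put
\[
\chi_Q=\inf_{I_Q^{**}}\chi,\qquad e_Q=\sup_{I_Q^{**}}\big(\ell(Q)|\nabla\chi|+\ell(Q)^2|\nabla^2\chi|\big).
\]
Then $e_Q\lesssim1$ if $\ell(Q)\approx\eps$, and $e_Q\lesssim\ell(Q)/\ell(R)$ otherwise. Thus $\sum_{Q\ni x}e_Q\lesssim1$. With \eqref{embed}, for every $a>0$ and every $w$-Carleson sequence $\kappa$,
\begin{equation}\label{emb2}
\sum_{Q\in\cD_R}(\kappa_Q^2+e_Q)\,m_Q(h)^a\,w(Q)\lesssim\int_{CR}(h^*)^a\,dw.
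\end{equation}
Since $o_Q(\chi h^a)\lesssim\chi_Q\,o_Q(h^a)+e_Q\,m_Q(h)^a$, Proposition \ref{prop:bil} gives, for $F$ and $\kappa$ as there,
\begin{equation}\label{bil2}
\Big|\int_\Omega\chi\,h^a\,LF\,dW\Big|\lesssim\sum_{Q\in\cD_R}\kappa_Q\,\chi_Q\,o_Q(h^a)\,w(Q)+\int_{CR}(h^*)^a\,dw.
\end{equation}
All these constants are independent of $\eps$.

The left-hand side in the next proposition is the square of the $L^2(w)$ norm of a discrete conical square function. For adjoint \emph{solutions}, area integral estimates with respect to their own elliptic measure are in \cite{EK}. Here the underlying measure is $dw$.

\begin{proposition}\label{prop:square}
For every $R$,
\[
\sum_{Q\subset R}m_Q(h)^{\gamma-2}\,o_Q(h)^2\,w(Q)\lesssim\int_{CR}(h^*)^\gamma\,dw.
\]
\end{proposition}

\begin{proof}
Call the right-hand side $\mathcal I$, and let $J=\sum_Q\chi_Q\,\ell(Q)\,\nu(I_Q^{**})$, which is finite. The sets $I_Q^{**}$ have bounded overlap, so
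\[
J\lesssim\int\chi s\,d\nu=-\int\chi\,h^\gamma\,Ls\,dW-\int h^\gamma\big(2A\nabla_X\chi\cdot\nabla_Xs+s\,L\chi\big)\,dW.
\]
On $I_Q$ the last parenthesis is $O(e_Q/\ell(Q))$. Hence the last integral is $O(\mathcal I)$ by \eqref{emb2}. For the other one we use \eqref{bil2} with $F=s$, followed by the Cauchy--Schwarz inequality, Lemma \ref{lem:osc} and \eqref{emb2}:
\[
J\lesssim\Big(\sum_Q\chi_Q\frac{o_Q(h^\gamma)^2}{m_Q(h)^\gamma}\,w(Q)\Big)^{\frac12}\Big(\sum_{Q\in\cD_R}\kappa_Q^2\,m_Q(h)^\gamma\,w(Q)\Big)^{\frac12}+\mathcal I\lesssim J^{\frac12}\mathcal I^{\frac12}+\mathcal I.
\]
Thus $J\lesssim\mathcal I$. We have $\chi_Q=1$ if $Q\subset R$ and $\ell(Q)\ge16\eps$. Apply Lemma \ref{lem:osc} once more and let $\eps\to0$.
\end{proof}

\section{Proofs of the main results}\label{sec:proofs}

We first prove parts $(a)$ and $(b)$ of Theorem \ref{thm:RH}. We then estimate $\cN u_f$ for data supported in a cube. This gives Theorem \ref{thm:main}, and also part $(c)$ of Theorem \ref{thm:RH}.

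\subsection{Proof of Theorem \ref{thm:RH}, parts $(a)$ and $(b)$}

We begin with $(a)$, and assume at first that $\psi$ is smooth.

\emph{Step 1: the adjoint elliptic measure.} Put $k(x)=\partial_tU(x,\psi(x))>0$ and $d\mu=k\,dw$. By Green's formula, with $\mathbf n=(-\nabla\psi,1)$,
\[
d\tom^Y(x)=(A\mathbf n\cdot\mathbf n)\ \partial_tG\big((x,t),Y\big)\big|_{t=\psi(x)}\ dw(x).
\]
Fix a small power of two $\tau$. Let $P\subset Q$ with $\ell(P)=\tau\ell(Q)$, and let $Y\in I_P^*$. The comparison principle and Lemma \ref{lem:green}$(b)$ show that $G(\cdot,Y)/U\approx(k_Qw(Q))^{-1}$ near the part of $\partial\Omega$ above $Q$. The constants depend on $\tau$. Therefore
\begin{equation}\label{pole}
\tom^Y(E)\approx\frac{\mu(E)}{k_Q\,w(Q)},\qquad E\subset Q.
\end{equation}
For each $Q$ choose two different children $Q^+$ and $Q^-$. Choose cubes $P^\pm$ of side $\tau\ell(Q)$ having the center of $Q^\pm$ as a vertex. By Lemma \ref{lem:basic}$(b)$ we can fix $\tau=\tau(n,\lambda,M)$ so that
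\begin{equation}\label{bourgain}
\tom^Y(\R^n\setminus Q^\pm)\le\tfrac18,\qquad Y\in I_{P^\pm}^*.
\end{equation}
Taking $E=Q$ in \eqref{pole}, we find
\begin{equation}\label{kQ}
k_Q\approx\fint_Qk\,dw.
\end{equation}
By Harnack's inequality, $\mu$ is then dyadically doubling.

\emph{Step 2: the $A_\infty$ property.} We follow \cite{KKPT}. Let $\eps>0$ be small, $N\ge1$, and let $E\subset R$ satisfy $\mu(E)\le\eps^{N+1}\mu(R)$. For $1\le j\le N$, let $\cF_j$ be the family of maximal cubes $Q\subset R$ with $\mu(E\cap Q)>\eps^{N+1-j}\mu(Q)$. Let $O_j$ be their union, and put $O_{N+1}=\emptyset$. Then $E\subset O_N\subset\dots\subset O_1$ up to a null set. By maximality and doubling,
\[
\mu(O_{j+1}\cap Q)\le\eps^{j-N}\mu(E\cap Q)\le C\eps\,\mu(Q),\qquad Q\in\cF_j.
\]
By \eqref{pole} and \eqref{kQ} we can fix $\eps$ so that $C\eps<1$ and $\tom^Y(O_{j+1}\cap Q)\le\frac18$ for $Y\in I^*_{P^\pm}$. In particular the families $\cF_j$ are disjoint. Define
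\[
h(Y)=1+\tom^Y\Big(\bigcup_{j=1}^N\bigcup_{Q\in\cF_j}Q^+\setminus O_{j+1}\Big).
\]
Then $\tL h=0$ and $1\le h\le2$. If $Q\in\cF_j$, the set in the definition of $h$ contains $Q^+\setminus O_{j+1}$ and misses $Q^-\setminus O_{j+1}$. By \eqref{bourgain}, $h\ge\frac74$ on $I_{P^+}^*$ and $h\le\frac54$ on $I_{P^-}^*$. We apply \eqref{neigh} along a chain from $P^+$ to $P^-$ and obtain
\[
w(Q)\lesssim\sum_{P\subset Q,\ \ell(P)=\tau\ell(Q)}o_P(h)^2\,w(P).
\]
Each $P$ determines $Q$. Proposition \ref{prop:square} with $\gamma=\frac12$ now gives
\[
N\,w(E)\le\sum_{j=1}^N\sum_{Q\in\cF_j}w(Q)\lesssim\sum_{P\subset R}o_P(h)^2\,w(P)\lesssim w(R).
\]
Fixing $N$ large, we get $c>0$ such that $w(E)\ge\frac12w(R)$ implies $\mu(E)\ge c\,\mu(R)$. This is the dyadic $A_\infty$ condition for $k$ with respect to $dw$. It implies that $(\fint_Rk^{q_0}\,dw)^{1/q_0}\lesssim\fint_Rk\,dw$ for some $q_0=q_0(n,\lambda,M)>1$. By \eqref{kQ} and the dyadic maximal theorem, $(\mathrm{RH}_{q_0})$ follows.

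\emph{Step 3: general $\psi$.} Apply the above to the smooth functions $\psi_{1/j}$, which have Lipschitz constant at most $M$. Normalize the corresponding solutions $U_j$ at a fixed point. By Lemma \ref{lem:basic}, a subsequence converges locally uniformly to a positive solution in $\Omega$ which vanishes on $\partial\Omega$. Each $k_Q$ converges as well, and Fatou's lemma completes the proof of $(a)$.

For $(b)$, let $Q\subset R$ and let $X_0$ be the boundary point below $X_Q$. Since $\Omega$ is convex, there is an exterior ball $B(Z,\ell(R))$ touching $\partial\Omega$ at $X_0$. For $\beta=\beta(n,\lambda)$ large, $1-(\ell(R)/|X-Z|)^\beta$ is a supersolution. By Lemma \ref{lem:basic}$(c)$, $U\lesssim U(X_R)$ in $\Omega\cap B(Z,3\ell(R))$. The maximum principle gives $U(X_Q)\lesssim U(X_R)\,\ell(Q)/\ell(R)$, that is, $k_R^*\lesssim k_R$. \qed

\subsection{Data supported in a cube}\label{sec:atoms}

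\begin{proposition}\label{prop:atom}
Assume $(\mathrm{RH}_q)$. If $f$ is supported in $3R$ and $\Lip f\le1$, then for every measurable $\theta\ge0$
\[
\int_{\R^n}\cN u_f\,\theta\,dw\lesssim w(R)\,\inf_R\cM^w_{q'}\theta.
\]
\end{proposition}

\begin{proof}
We may assume that $\theta$ is bounded. Denote the right-hand side by $\mathcal T$, and note that $\int_{CR}\theta\,dw\lesssim\mathcal T$.

\emph{Step 1: linearization.} Let $F=\eta_R(s)f_s(x)$ and $V=u_f-F$. Since $|f|\lesssim\ell(R)$, we have $\cN F\lesssim\one_{CR}$, and $F$ contributes $O(\mathcal T)$. The function $F$ is supported in $19R\times[0,8\ell(R)]$ and $|LF|\lesssim1/s$. We claim that
\[
V(X)=\int_\Omega G(X,Y)\,LF(Y)\,dW(Y).
\]
Indeed, by Lemma \ref{lem:green}$(a)$ the contributions of the dyadic layers in $s$ form a uniformly convergent series. So both sides are bounded, vanish on $\partial\Omega$, and solve the same equation.

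For each $Q$, let $Z_Q$ maximize $|V|$ over the closure of $\bigcup_{x\in Q}\Gamma(x)\cap\{\ell(Q)/2<s\le\ell(Q)\}$. Then $\delta(Z_Q)\approx\ell(Q)$, $|Z_Q-X_Q|\lesssim\ell(Q)$, and
\[
\cN V(x)\lesssim\sup_{Q\ni x}\frac{|V(Z_Q)|}{\ell(Q)}.
\]
By monotone convergence we may restrict the supremum to a finite family of cubes. We may also assume that all the $V(Z_Q)$ in the family have the same sign. So it suffices to show that, for any pairwise disjoint sets $E_Q\subset Q$, finitely many of them non-empty,
\begin{equation}\label{goal}
\Big|\sum_Q\theta_Q\,\frac{w(Q)}{\ell(Q)}\,V(Z_Q)\Big|\lesssim\mathcal T,\qquad\theta_Q:=\frac1{w(Q)}\int_{E_Q}\theta\,dw.
\end{equation}

\emph{Step 2: an adjoint supersolution.} Let $B_Q=B(Z_Q,\delta(Z_Q)/2)$. By Lemma \ref{lem:green}$(b)$ and the maximum principle, $\frac{w(Q)}{\ell(Q)}G(Z_Q,\cdot)\le C_1$ outside $B_Q$. Choose a smooth, concave, non-decreasing function $\Theta$ with $\Theta(y)=y$ on $[0,C_1]$, and constant on $[2C_1,\infty)$. Set
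\[
G_Q=\Theta\Big(\frac{w(Q)}{\ell(Q)}\,G(Z_Q,\cdot)\Big),\qquad h=\sum_Q\theta_Q\,G_Q.
\]
Unless all $\theta_Q$ vanish, $h$ is smooth, positive and bounded, and $\tL h\le0$. By Lemma \ref{lem:green}$(a)$,
\[
\Big|\frac{w(Q)}{\ell(Q)}V(Z_Q)-\int G_Q\,LF\,dW\Big|\le\frac{w(Q)}{\ell(Q)}\int_{B_Q}G(Z_Q,\cdot)\,|LF|\,dW\lesssim w(Q).
\]
This error vanishes unless $B_Q$ meets the support of $F$, which forces $Q\subset CR$. The errors in \eqref{goal} therefore add up to $O(\int_{CR}\theta\,dw)$. It remains to prove
\begin{equation}\label{goal2}
\Big|\int_\Omega h\,LF\,dW\Big|\lesssim\mathcal T.
\end{equation}

\emph{Step 3: the maximal function of $h$.} We claim that
\begin{equation}\label{hstar}
h^*\lesssim\cM^w_{q'}\theta.
\end{equation}
Let $Y\in I_P^{**}$. Given $Q$, let $S\supset P$ be the smallest dyadic cube with $\ell(S)\ge\ell(Q)$ and $Q\subset3S$. Then $\ell(S)\approx\delta(Z_Q)+|Z_Q-Y|$, and
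\[
G_Q(Y)\lesssim\Big(\frac{\ell(P)}{\ell(S)}\Big)^\alpha\,\frac{k_Q\,w(Q)}{k_S\,w(S)}.
\]
For $Y\notin B_Q$ this is Lemma \ref{lem:green}$(c)$. For $Y\in B_Q$ the right-hand side is comparable to $1$, and $G_Q\le2C_1$. We now sum over $Q$. Since the sets $E_Q$ are disjoint, H\"older's inequality and $(\mathrm{RH}_q)$ on the $3^n$ dyadic cubes forming $3S$ give
\begin{align*}
h(Y)&\lesssim\sum_{S\supset P}\Big(\frac{\ell(P)}{\ell(S)}\Big)^\alpha\frac1{w(S)}\sum_{\substack{Q\subset3S\\ \ell(Q)\le\ell(S)}}\int_{E_Q}\theta\,\frac{k_Q}{k_S}\,dw\\
&\lesssim\sum_{S\supset P}\Big(\frac{\ell(P)}{\ell(S)}\Big)^\alpha\Big(\fint_{3S}\theta^{q'}dw\Big)^{1/q'}\lesssim\inf_P\cM^w_{q'}\theta.
\end{align*}
This is \eqref{hstar}.

\emph{Step 4: conclusion.} Fix $\gamma\in(0,1)$ with $2-\gamma<q'$. We have $LF=\eta_R\,Lf_s+E$, where $|E|\lesssim1/\ell(R)$ and $E$ is supported in $19R\times[4\ell(R),8\ell(R)]$. The term $E$ contributes at most $C\int_{CR}h^*\,dw$ to \eqref{goal2}.

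By Lemma \ref{lem:green}$(a)$ and dominated convergence, the other term is the limit of $\int\chi\,h\,Lf_s\,dW$ as $\eps\to0$. We estimate it with \eqref{bil2} for $a=1$. The family $\cD_R$ is covered by boundedly many dyadic cubes of size comparable to $\ell(R)$. So Proposition \ref{prop:square} and \eqref{emb2} give
\begin{align*}
\sum_{Q\in\cD_R}\kappa_Q\,o_Q(h)\,w(Q)
&\le\Big(\sum_{Q\in\cD_R}\frac{o_Q(h)^2}{m_Q(h)^{2-\gamma}}\,w(Q)\Big)^{\frac12}\Big(\sum_{Q\in\cD_R}\kappa_Q^2\,m_Q(h)^{2-\gamma}\,w(Q)\Big)^{\frac12}\\
&\lesssim\Big(\int_{CR}(h^*)^\gamma\,dw\Big)^{\frac12}\Big(\int_{CR}(h^*)^{2-\gamma}\,dw\Big)^{\frac12}.
\end{align*}
The exponents $\gamma$, $1$ and $2-\gamma$ are all smaller than $q'$. Hence \eqref{hstar} and \eqref{CR} yield \eqref{goal2}.
\end{proof}

\subsection{Proof of Theorem \ref{thm:main}}

For $x\ne y$, the point $(x,\psi(x)+2|x-y|)$ lies in $\Gamma(x)\cap\Gamma(y)$. So $2\cN u_f$ is a Haj\l asz gradient of $f$, which gives the inequality $\gtrsim$ in \eqref{mainest}.

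For the other inequality, let $g\in L^p(vdw)$ be a Haj\l asz gradient of $f$, which we may assume is not constant. Set $g=\infty$ on the exceptional set. By the Vitali--Carath\'eodory theorem, at the cost of doubling its norm, we may assume that $g$ is lower semicontinuous and that \eqref{haj} holds for all $x\ne y$. The sets $O_j=\{g>2^j\}$ have finite $v\,dw$-measure, so $O_j\neq\R^n$. Lemma \ref{lem:atoms} and Proposition \ref{prop:atom} give, for every $\theta\ge0$,
\begin{equation}\label{sparse}
\int\cN u_f\,\theta\,dw\lesssim\sum_{j\in\mathbb Z}2^j\int_{O_j}\cM^w_{q'}\theta\,dw\lesssim\int g\ \cM^w_{q'}\theta\,dw.
\end{equation}
If $p>1$, then $\cM^w_{q'}$ is bounded on $L^{p'}(v^{1-p'}dw)$ by \eqref{AM}, and duality gives $\|\cN u_f\|_{L^p(vdw)}\lesssim\|g\|_{L^p(vdw)}$. If $p=1$, then $v\in A_1(w)\cap RH_{q'}(w)$. Hence $\cM^w_{q'}v\lesssim v$, and we take $\theta=v$ in \eqref{sparse}.

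To prove the converse, fix $R$. Let $R'$ be a translate of $R$ at distance $K\ell(R)$, with $K$ a large constant, and let $f=\dist(\cdot,\R^n\setminus R')$. Then $\one_{R'}$ is a Haj\l asz gradient of $f$. By Lemma \ref{lem:basic}$(a)$ and $(b)$, $u_f(X_R)\gtrsim\ell(R)$. The comparison principle gives $u_f\gtrsim U/k_R$ on $\{x\in R,\ 0<t-\psi(x)\le\ell(R)\}$. So $\cN u_f\gtrsim k_R^*/k_R$ on $R$. Since $w(R')\approx w(R)$, estimate \eqref{mainest} with $v\equiv1$ implies $(\mathrm{RH}_p)$. \qed

\subsection{Proof of Theorem \ref{thm:RH}, part $(c)$}

We assume $M\le1$, so that the constants below depend only on $n$ and $\lambda$. Fix $R$ and write $\ell=\ell(R)$. After a vertical translation, $\psi(x_R)=0$. For a large constant $K$, consider the box
\[
T=\{x\in KR,\ 0<t-\psi(x)<K\ell\}.
\]
Let $f=\zeta\psi$, where $\zeta$ is a standard cut-off equal to $1$ on $KR$ and supported in $2KR$. Then $\Lip f\lesssim M$ and $|u_f|\lesssim M\ell$.

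The function $H=t-u_f$ solves $LH=0$ and vanishes on the bottom of $T$. It satisfies $H\ge-CM\ell$ on the sides and, if $M$ is small, $H\ge\ell$ on the top. Let $z_1$ and $z_2$ be the elliptic measures in $T$ of the top and of the sides. Then $H\ge\ell z_1-CM\ell z_2$. On the set $\{x\in R,\ 0<t-\psi(x)\le\ell\}$ the comparison principle gives $z_2\lesssim U/U(X_R)\lesssim z_1$. For small $M$ it follows that $U\lesssim k_RH$ on this set.

For $x\in R$ and $\sigma>0$ we have $H(x,\psi(x)+\sigma)\le\sigma(1+\cN u_f(x))$. Therefore
\[
k_R^*\le C_1k_R\,(1+\cN u_f)\qquad\text{on }R.
\]
By part $(a)$ and Proposition \ref{prop:atom} with $\theta\equiv1$, applied to an ancestor of $R$, we have $\int\cN u_f\,dw\le C_2M\,w(R)$. Take $C_1\ge1$. The maximal cubes $Q\subset R$ with $k_Q>2C_1k_R$ then have total $w$-measure at most $C_2M\,w(R)$. By Harnack's inequality they satisfy $k_Q\le C_3k_R$, where we may take $C_3\ge2C_1$. Iterating,
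\[
w\big(\{x\in R:\ k_R^*(x)>C_3^jk_R\}\big)\le(C_2M)^j\,w(R),\qquad j\ge1.
\]
Thus $(\mathrm{RH}_q)$ holds as soon as $C_3^qC_2M\le\frac12$. \qed

\section{Unweighted estimates}\label{sec:unw}

We now take $v=w^{-1}$ in Theorem \ref{thm:main}. In the notation of \cite{CMP}, let
\[
r_w=\inf\{r:w\in A_r\},\qquad s_w=\inf\{r:w\in RH_{r'}\}.
\]

\begin{corollary}\label{cor:unw}
If $s_w<p<p_+/r_w$, then $\|\cN u_f\|_{L^p(\R^n)}\approx\|\nabla f\|_{L^p(\R^n)}$ for every compactly supported Lipschitz function $f$.
\end{corollary}

\begin{proof}
Choose $q$ with $p\,r_w<q<p_+$. Then $(\mathrm{RH}_q)$ holds and $w\in RH_{p'}\cap A_{q/p}$. By \eqref{dual}, $w^{-1}\in A_p(w)\cap RH_{(q/p)'}(w)$. Apply Theorem \ref{thm:main}.
\end{proof}

The next examples show that the restrictions from below and from above are both real, and that they can be incompatible.

\begin{proposition}\label{prop:ex}
Let $0<\beta<1$. There is a smooth matrix $A(x)$ satisfying \eqref{ellip} for some $\lambda$, and equal to the identity for $|x|\le\frac12$, with the following properties. Let $f\in C_c^\infty(\R^n)$ be non-negative and not identically zero.
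\begin{enumerate}
\item[$(a)$] If $\psi\le0=\psi(0)$, then $\cN u_f(x)\ge c|x|^{-1-\beta}$ for large $|x|$ and some $c>0$.
\item[$(b)$] If $\psi(x)=-\sqrt3\,|x_1|$ and $f=0$ near the origin, then $\cN u_f(x)\ge c|x_1|^{-2/5}$ for small $|x|$, $x_1\ne0$, and some $c>0$.
\end{enumerate}
\end{proposition}

\begin{proof}
Write $r=|x|$, $e=x/r$ and $K=2/\beta$. Let $\Pi$ be the orthogonal projection of $\R^{n+1}$ onto $\{(y,0):y\cdot e=0\}$. For $r\ge1$ set
\[
A=(e,K)\otimes(e,K)+(0,1)\otimes(0,1)+\eps\,\Pi,
\]
with $\eps>0$ to be chosen. On $\frac12\le r\le1$ interpolate smoothly between this matrix and the identity, by convex combinations. For a function $\phi=\phi(r,t)$ and $r\ge1$,
\[
L\phi=(\partial_r+K\partial_t)^2\phi+\partial_t^2\phi+\eps\,\frac{n-1}r\,\partial_r\phi.
\]
The second order part is the Laplacian in the variables $(r,t-Kr)$. In the cone $\{t\ge Kr\}$ write $r=\rho\sin\vartheta$ and $t-Kr=\rho\cos\vartheta$, with $0\le\vartheta\le\frac\pi2$. Define
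\[
\phi=\rho^{-\beta}\Big(\frac\pi2-\vartheta\Big)^2.
\]
Its Laplacian in those variables is at least $2\rho^{-\beta-2}$. At $\vartheta=0$ we have $\partial_r\phi=(\frac{\pi^2}2-\pi)\rho^{-\beta-1}$. Hence there is $\vartheta_1>0$ such that $\partial_r\phi\ge\rho^{-\beta-1}$ for $\vartheta\le\vartheta_1$. For $\vartheta\ge\vartheta_1$ we have $|\partial_r\phi|/r\le C\rho^{-\beta-2}$. So we can fix $\eps$ such that $L\phi>0$ for $r\ge1$.

If $0<r<1$ and $\rho$ is large, then $\vartheta\le\vartheta_1$, and the Hessian of $\phi$ in $\R^{n+1}$ equals $r^{-1}\partial_r\phi\,\Pi+O(\rho^{-\beta-2})$. Since $n\ge2$, we have $\Pi\neq0$, and $L\phi\ge\lambda\rho^{-\beta-1}-C\rho^{-\beta-2}>0$. Thus, for some $\rho_0$, $L\phi>0$ off the axis in
\[
O=\{t>Kr,\ \rho>\rho_0\}.
\]

In the situation of $(a)$ we have $\overline O\subset\Omega$, and $u_f>0$ in $\Omega$. The function $\phi$ vanishes on the conical part of $\partial O$, and the rest of $\partial O$ is compact. So $c\phi\le u_f$ on $\partial O$ for some $c>0$. Also $\phi\to0$ at infinity. The function $c\phi-u_f$ has no local maximum in $O$ off the axis, because it is a strict subsolution there. It has none on the axis, because $u_f$ is smooth and $\partial_r\phi>0$ at $r=0$. Therefore $u_f\ge c\phi$ in $O$, and $u_f(0,t)\ge ct^{-\beta}$ for large $t$. Since $(0,2|x|)\in\Gamma(x)$, part $(a)$ follows.

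In the situation of $(b)$, near the origin $L$ is the Laplacian and $\Omega$ is a wedge of opening $5\pi/3$. The function $\operatorname{Re}(t+ix_1)^{3/5}$ is positive and harmonic in this wedge and vanishes on its faces. The comparison principle gives $u_f(x,0)\ge c|x_1|^{3/5}$ for small $|x|$. Since $(x,0)\in\Gamma(x)$, part $(b)$ follows.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:intro}]
Part $(c)$ follows from Theorem \ref{thm:RH}$(a)$ and Theorem \ref{thm:main} with $v\equiv1$.

For $(a)$, \eqref{wRH} and Gehring's lemma give $\eps\in(0,1)$ and $r_0>1$ such that $w\in RH_{(n-\eps)'}\cap A_{r_0}$. These numbers and the constants depend only on $n$ and $\lambda$. Given $p>n-\eps$, take $q=p\,r_0$. By Theorem \ref{thm:RH}$(b)$ or $(c)$, $(\mathrm{RH}_q)$ holds, and we conclude as in Corollary \ref{cor:unw}.

For $(b)$, use Proposition \ref{prop:ex}$(a)$ with $\psi=0$ and $p(1+\beta)\le n$.

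For $(d)$, take $\beta=\frac15$, a Lipschitz function $\psi\le0$ equal to $-\sqrt3\,|x_1|$ near the origin, and $f$ as in Proposition \ref{prop:ex}$(b)$. The behavior at infinity excludes $p\le5n/6$, and the behavior at the origin excludes $p\ge5/2$. For $n\ge3$ no exponent is left.
\end{proof}

\begin{remark}\label{rem:meas}
Let $A=A(x)$ be merely measurable and satisfy \eqref{ellip}. Let $A^{(j)}(x)$ be smooth matrices with the same ellipticity constant which converge to $A$ almost everywhere. By the Krylov--Safonov estimates, a subsequence of the corresponding solutions $u_f^{(j)}$ converges locally uniformly in $\overline\Omega$. Such limits are the \emph{good solutions} of the Dirichlet problem; they need not be unique \cite{Na}. For any of them $\cN u\le\liminf_j\cN u_f^{(j)}$ along the subsequence. By Fatou's lemma, Theorem \ref{thm:intro}$(a)$ holds for all these solutions, with the same constants.
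\end{remark}

\begin{remark}
In the half-space, $|\partial_tu_f(x,0)|\le\cN u_f(x)$ for $f\in C_c^\infty(\R^n)$. So the Dirichlet-to-Neumann map satisfies
\[
\|\partial_tu_f(\cdot,0)\|_{L^p(\R^n)}\lesssim\|\nabla f\|_{L^p(\R^n)},\qquad n-\eps<p<\infty,
\]
with a constant depending only on $n$, $\lambda$ and $p$. For $n=2$ this range contains $p=2$.
\end{remark}

\appendix

\section{Decomposition of the boundary data}

The following is the usual decomposition by Lipschitz truncation; compare \cite{BD}.

\begin{lemma}\label{lem:atoms}
Let $f$ be bounded and Lipschitz. Let $g:\R^n\to[0,\infty]$ be lower semicontinuous and satisfy \eqref{haj} for all $x\neq y$. Assume that $O_j=\{g>2^j\}\ne\R^n$ for all $j\in\mathbb Z$. Then for each $j$ there are a family $\mathcal R_j$ of disjoint dyadic cubes contained in $O_j$, and functions $f_{j,R}$, $R\in\mathcal R_j$, supported in $3R$, such that
\[
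\Lip f_{j,R}\lesssim2^j,\qquad\cN u_f\le\sum_{j\in\mathbb Z}\sum_{R\in\mathcal R_j}\cN u_{f_{j,R}}.
\]
\end{lemma}

\begin{proof}
The restriction of $f$ to $\R^n\setminus O_j$ is $2^{j+1}$-Lipschitz. Extend it to a function $f^j$ on $\R^n$ with $\Lip f^j\le2^{j+1}$ and $|f^j|\le\|f\|_\infty$. When $2^{j+1}\ge\Lip f$, take $f^j=f$. The difference $f^{j+1}-f^j$ vanishes outside $O_j$, so
\[
|f^{j+1}-f^j|\lesssim2^j\dist(\cdot,\R^n\setminus O_j).
\]
Let $\mathcal R_j$ be the Whitney cubes of $O_j$. Define $f_{j,R}$ by multiplying $f^{j+1}-f^j$ by the associated partition of unity. These functions have the stated supports and Lipschitz constants, and $\sum_R|f_{j,R}|\le2\|f\|_\infty$.

By dominated convergence with respect to $\omega^X$,
\[
u_f-u_{f^i}=\sum_{j\ge i}\sum_{R\in\mathcal R_j}u_{f_{j,R}}\qquad\text{in }\overline\Omega.
\]
Along a sequence $i\to-\infty$, the functions $f^i$ converge boundedly and pointwise to a constant, and then so do the $u_{f^i}$. Since $\cN$ does not see constants, the lemma follows.
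\end{proof}

\end{document}
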